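# Supersymmetry and S-duality for arbitrary gauge groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reductive groups $H\subset G$ and a representation $N$ of $H$ define a boundary condition with Hamiltonian space $M=T^*(G\times^HN)$. Its S-dual $M^\vee$ is given by the construction of Braverman, Finkelberg and Nakajima. We determine when such a boundary condition can face a Nahm pole $e$ without breaking supersymmetry, and we prove that the answer is invariant under S-duality: the moment image of $M$ meets the Slodowy slice of $e$ if and only if the moment image of $M^\vee$ meets the closure of the Barbasch–Vogan dual of $e$. Both conditions are decided by minimizing an explicit piecewise quadratic function. No sphericity is assumed.

We also prove that $M^\vee$ is always a variety with symplectic singularities. In particular, this holds for the Moore–Tachikawa varieties of all reductive groups.

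**Contents.** 1. Introduction · 2. Boundary conditions, Nahm poles and S-dual varieties · 3. Supersymmetry inequalities · 4. S-dual varieties have symplectic singularities · 5. The proof of the main theorem · 6. An algorithm for supersymmetry · 7. Examples

## 1. Introduction

### 1.1. Motivation and key ideas

A configuration of branes may have no supersymmetric vacuum. The basic obstruction is the s-rule of Hanany and Witten [HW], which forbids two D3-branes between the same NS5-brane and D5-brane. Gaibisso [Ga] proved that in affine type A this rule is exactly the condition for a bow variety to be non-empty, and reduced it to finitely many inequalities. It follows that non-emptiness is invariant under S-duality, which in that setting exchanges the two kinds of 5-branes.

These arguments are specific to unitary groups. For a general gauge group $G$ there are no branes to move, and one works with the boundary conditions of Gaiotto and Witten [GW].

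- A stack of D5-branes becomes a *Nahm pole*, given by a nilpotent element $e\in\mathfrak g$.
- Other boundary conditions break $G$ to a subgroup $H$ and add matter in a representation $N$. They give the space $M=T^*(G\times^HN)$.

S-duality replaces $G$ by its Langlands dual $\check G$, and $M$ by an affine scheme $M^\vee$ defined using the affine Grassmannian [BFN2, Na, BZSV]. It is expected to replace the Nahm pole by the closure of the dual orbit $d(e)$, up to a finite cover [GW, CDT].

This raises two questions. Is $M^\vee$ an algebraic variety, with the singularities expected of a moduli space of vacua? What is the s-rule for $G$, and does S-duality preserve it? We answer both.

Several cases of the first question are known. Coulomb branches, which include balanced bow varieties [NT], are normal varieties [BFN1] with symplectic singularities [Bel]. Moore–Tachikawa varieties [MT] of type A are Coulomb branches [BFN2]. Gannon [Gan] treated the affine closure of $T^*(\check G/\check U)$. Ginzburg [Gi] proves normality for many S-duals, including those of $T^*(G/H)$, and also treats symplectic singularities of duals attached to Coulomb branches. Dias and Ginzburg [DG] obtain symplectic singularities for duals of representations of products of general linear groups. We know of no earlier proof for general $(G,H,N)$, or for Moore–Tachikawa varieties outside type A.

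The second question amounts to finding the smallest nilpotent orbit in the moment image of $M^\vee$. For spherical varieties, this orbit is the Arthur $SL_2$ in the conjectures of [BZSV]; see also [GN]. For a regular Nahm pole, our inequalities are the temperedness criterion of Benoist and Kobayashi [BK].

Our proof computes one vector in two ways. This vector is the direction in which the degree of a monopole operator is most negative. On $M$, Luna's slice theorem identifies it with a characteristic determined by the generic stabilizer. On $M^\vee$, the hard Lefschetz theorem shows that the corresponding monopole operator vanishes nowhere, and this determines the smallest orbit.

### 1.2. Overview

Let $G$ and $H$ be connected complex reductive groups, $\phi:H\to G$ a homomorphism, and $N$ a representation of $H$. The S-dual $M^\vee$ has a moment map $\check\mu:M^\vee\to\check{\mathfrak g}^*$ (see §2.2).

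**Theorem** (see Theorem 4.1). *The scheme $M^\vee$ is a normal irreducible affine variety with symplectic singularities.*

Suppose now that $H\subset G$. Put $X=G\times^HN$ and $M=T^*X$, with moment map $\mu$. Knop attaches to $X$ a Levi subgroup $L\subset G$ (see §2.1). For a real coweight $\nu$ of $H$, set
$$
\Delta(\nu)=\tfrac12\sum_{\alpha\in\Phi_G}|\alpha(\nu)|-\sum_{\alpha\in\Phi_H}|\alpha(\nu)|+\sum_{\xi\in\operatorname{wt}N}|\xi(\nu)|,
$$
where $\Phi$ denotes the set of all roots. Let $h_X$ be a point where $\Delta(\nu)+\frac12|\nu|^2$ is minimal. We will see that $h_X$ is the characteristic of a nilpotent orbit $\check{\mathbb O}_X\subset\check{\mathfrak g}$.

**Theorem** (see Theorem 5.1). *For a nilpotent $e\in\mathfrak g$ with Slodowy slice $\mathcal S_e$, the following are equivalent.*

*(a) $\mu^{-1}(\mathcal S_e)\neq\varnothing$.*

*(b) $\check\mu^{-1}(\overline{d(e)})\neq\varnothing$.*

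*(c) $e$ lies in the closure of the Richardson orbit of $L$.*

*(d) $\check{\mathbb O}_X\subset\overline{d(e)}$.*

*If $e$ is regular, they hold if and only if $\Delta\geq0$.*

Condition (a) says that the system formed by $M$ and the Nahm pole has a vacuum. Condition (b) says the same of the S-dual system.

Our setting is an interval, with matter of cotangent type. The theorem therefore complements the result of [Ga] on the circle and does not contain it. Example 7.1 recovers the inequalities of [Ga] for one NS5-brane.

Section 2 collects definitions and known results. Section 3 computes $h_X$. Sections 4 and 5 prove the two theorems. Section 6 gives the resulting algorithm, and Section 7 gives examples.

## 2. Boundary conditions, Nahm poles and S-dual varieties

### 2.1. Boundary conditions and Nahm poles

A *boundary condition* for $G$ is a triple $(H,\phi,N)$ as above. Fix maximal tori with $\phi(T_H)\subset T$, and put $\Lambda=X_*(T_H)$. The Weyl groups are $W_H$ and $W_G$. The dominant conjugate of a coweight $\nu$ of $G$ is $\nu^+$.

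The trace form of a faithful representation of $G$ gives an inner product on $\mathfrak t_{\mathbb R}$. We use it to identify $\mathfrak t$ with $\mathfrak t^*=\check{\mathfrak t}$, and each of $\mathfrak g,\check{\mathfrak g}$ with its dual.

If $H\subset G$, then $M=G\times^HE$, where
$$
E=\mathfrak h^\perp\oplus N\oplus N^*.
$$
This is an orthogonal representation of $H$.

**Theorem 2.1** (Knop [Kn1, Kn2]). *Let $H\subset G$. There are a parabolic subgroup $P=LU_P$ of $G$ and a subgroup $[L,L]\subset S\subset L$ such that $S$ is a generic stabilizer for $M$, and*
$$
\overline{\mu(M)}=G\cdot\big((\mathfrak l\cap\mathfrak s^\perp)+\mathfrak u_P\big).
$$

Thus the nilpotent elements of $\overline{\mu(M)}$ form the set $G\cdot\mathfrak u_P$. This is the closure of the Richardson orbit of $L$.

Let $d$ denote Barbasch–Vogan duality between the nilpotent orbits of $\mathfrak g$ and $\check{\mathfrak g}$, in either direction [BV, Appendix]. It reverses the closure order and satisfies $\mathbb O\subset\overline{d^2(\mathbb O)}$. Hence
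$$
\mathbb O\subset\overline{d(\check{\mathbb O})}\iff\check{\mathbb O}\subset\overline{d(\mathbb O)}.\tag{2.1}
$$
It sends the orbit of a regular nilpotent element of $\check{\mathfrak l}$ to the Richardson orbit of $L$.

### 2.2. S-dual varieties

Put $\mathcal O=\mathbb C[[t]]$. Let $\mathcal A$ be the ring object on $\mathrm{Gr}_H$ of [BFN2]. It is the pushforward of the renormalized dualizing complex of
$$
R_{H,N}=\{(g,s)\in\mathrm{Gr}_H\times N(\mathcal O):s\in gN(\mathcal O)\}.
$$
Let $\mathcal R=\bigoplus_VV^*\otimes\mathrm{IC}_V$ be the regular sheaf on $\mathrm{Gr}_G$, where $V$ runs over the irreducible representations of $\check G$.

**Definition 2.2** ([BFN2, §5], [Na]). The *S-dual* is $M^\vee=\operatorname{Spec}A$, where
$$
A=H^*_{H(\mathcal O)}(\mathrm{Gr}_H,\mathcal A\otimes^!\phi^!\mathcal R).
$$

The algebra $A$ is commutative. Loop rotation gives it a Poisson bracket, for which the action of $\check G$ is Hamiltonian. The space
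$$
A_V=H^*_{H(\mathcal O)}(\mathrm{Gr}_H,\mathcal A\otimes^!\phi^!\mathrm{IC}_V)=(A\otimes V)^{\check G}
$$
consists of the equivariant maps $M^\vee\to V$.

For a representation $F$ of $T_H$, write
$$
\rho_F(\nu)=\tfrac12\sum_{\xi\in\operatorname{wt}F}|\xi(\nu)|.
$$
For example, $\dim\mathrm{Gr}_H^\nu=\rho_{\mathfrak h}(\nu)$. We use four known facts.

**(F1) Coulomb branches** [BFN1, §§4, 6]. The Coulomb branch $\mathcal M_C=\operatorname{Spec}H^*_{H(\mathcal O)}(\mathcal A)$ is a normal irreducible variety of dimension $2\operatorname{rk}H$. Its smooth locus is symplectic.

For $H=T_H$, its ring has a basis $r^\nu$, $\nu\in\Lambda$, over $\mathbb C[\mathfrak t_H]$. One has $r^\nu r^{-\nu}=\prod_\xi\xi^{|\xi(\nu)|}$. If no weight $\xi$ of $N$ takes opposite signs on $\nu$ and $\nu'$, then $r^\nu r^{\nu'}=r^{\nu+\nu'}$.

We use the monopole grading, in which $\deg r^\nu=2\rho_N(\nu)$. It differs from the cohomological grading by a character of $\pi_1(H)$. We grade $A$ in the same way. The resulting $\mathbb C^\times$-action commutes with $\check G$, and $\check\mu$ has weight $2$.

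**(F2) The Kostant slice** [BF], [BFN2, §5]. For the Kostant slice $\Sigma\subset\check{\mathfrak g}^*$, there is a Poisson isomorphism $\check\mu^{-1}(\Sigma)\cong\mathcal M_C$. Indeed, $A$ corresponds to $\phi_*\mathcal A$ under derived Satake, and Kostant–Whittaker reduction corresponds to equivariant cohomology, with or without loop rotation.

**(F3) Costalks** [GR]. For $\nu\in X_*(T)$, the module $C_\nu=H_T^*(i_\nu^!\mathcal R)$ is free over $\mathbb C[\mathfrak t]$. The summand coming from $\mathrm{IC}_{V_\lambda}$ vanishes unless $\nu^+\le\lambda$. It lies in degrees at least $\rho_{\mathfrak g}(\nu)$, all of the same parity as $\rho_{\mathfrak g}(\nu)$. For $\lambda=\nu^+$, it has one generator, in degree $\rho_{\mathfrak g}(\nu)$.

Let $\widetilde{\mathfrak g}\to\check{\mathfrak g}^*\times_{\mathfrak t/W_G}\mathfrak t$ be the Grothendieck–Springer resolution for $\check G$. There is an equivariant algebra isomorphism
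$$
\bigoplus_{\nu\text{ dominant}}C_\nu\cong\bigoplus_{\nu\text{ dominant}}\Gamma(\widetilde{\mathfrak g},\mathcal O(\nu)).
$$
These line bundles are globally generated and have no higher cohomology [Br]. The action of $N_G(T)$ gives the same description for every Weyl chamber.

**(F4) Abelianization** [BFN1, §5]. Let $A^{\rm ab}$ be the algebra of the boundary condition $(T_H,\phi,N)$. Then
$$
A^{\rm ab}=\bigoplus_{\nu\in\Lambda}A^{\rm ab}_\nu,\qquad A^{\rm ab}_\nu=\big(C_{\phi\nu}\otimes_{\mathbb C[\mathfrak t]}\mathbb C[\mathfrak t_H]\big)\,r^\nu .
$$
Pushforward from $\mathrm{Gr}_{T_H}$ gives a $W_H$-equivariant algebra homomorphism
$$
A^{\rm ab}\to A\otimes_{\mathbb C[\mathfrak t_H]^{W_H}}\mathbb C[\mathfrak t_H].
$$
It becomes an isomorphism over $\mathbb C(\mathfrak t_H)$, and it is Poisson on invariants. The reference treats $G=1$. The proof applies to any ring object, since convolution with a class supported at $t^\nu$ is translation by $t^\nu$.

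Consequently each $a\in A$ has *components* $a_\nu\in A^{\rm ab}_\nu\otimes\mathbb C(\mathfrak t_H)$.

## 3. Supersymmetry inequalities

**Definition 3.1.** The *monopole dimension* is $\Delta=\rho_{\mathfrak g}-2\rho_{\mathfrak h}+2\rho_N$. The *supersymmetry inequalities* are the conditions $\Delta(\nu)\geq0$ for $\nu\in\Lambda$.

If $H\subset G$, then $\Delta=\rho_E-\rho_{\mathfrak h}$. For a reductive subgroup $S\subset H$, let $h_S$ be the real coweight of $S$ dual to the sum of its positive roots.

**Proposition 3.2.** *Let $H\subset G$ be connected reductive, and let $E$ be any orthogonal representation of $H$, with generic stabilizer $S$. Every minimum point of*
$$
q(\nu)=\rho_E(\nu)-\rho_{\mathfrak h}(\nu)+\tfrac12|\nu|^2
$$
*is $H$-conjugate to $h_S$.*

*Proof.* We use induction on $\dim H$. Trivial summands of $E$ do not matter, so assume $E^H=0$. Let $\nu_0$ be a minimum point, and let $E^{\nu_0}$ be the sum of the weight spaces whose weights vanish on $\nu_0$.

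*Suppose $E^{\nu_0}\neq0$.* This is an orthogonal representation of $Z_H(\nu_0)$, so its generic orbits are closed [Lu1]. Choose $v\neq0$ in such an orbit. By Luna's criterion [Lu3], the orbit $Hv$ is closed as well.

The slice representation $E_v$ of $H_v^\circ$ is orthogonal, and its generic stabilizer has identity component conjugate to $S^\circ$ [Lu2]. Since $E\cong\mathfrak h/\mathfrak h_v\oplus E_v$, the function $q$ for $(H_v^\circ,E_v)$ is the restriction of the function $q$ for $(H,E)$. Moreover $\nu_0\in\mathfrak h_v$ and $\dim H_v<\dim H$. The induction hypothesis applies.

*Suppose $E^{\nu_0}=0$.* Near $\nu_0$, the function $\rho_E$ is the linear form
$$
\zeta=\sum_{\xi(\nu_0)>0}\xi .
$$
The point $\nu_0$ is regular. Otherwise, if $\alpha(\nu_0)=0$, the one-sided derivatives of $q$ in the directions $\pm\alpha^\vee$ would have negative sum. Choose the positive roots so that $\nu_0$ is dominant. Vanishing of the gradient gives
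$$
\nu_0=h_H-\zeta .
$$
For each simple root $\beta$, this gives $\zeta(\beta^\vee)<2$.

Decompose $E$ into irreducible representations of the Levi subgroup with roots $\pm\beta$. Call a summand *cut* if $\nu_0$ takes both signs on its weights. A cut summand contributes at least $1$ to $\zeta(\beta^\vee)$, and any other summand contributes $0$.

Cut summands occur in pairs. Indeed, the dual of a cut summand is cut. A self-dual summand has even dimension, since $E$ has no zero weight. It is therefore symplectic, and occurs in $E$ with even multiplicity. As $\zeta(\beta^\vee)<2$, no summand is cut.

This holds for every $\beta$, so the sum of the weight spaces on which $\nu_0$ is positive is an $H$-submodule. Hence $\zeta$ is a character of $H$, and is orthogonal to $h_H$. Then $\zeta(\nu_0)=-|\zeta|^2\le0$. By the definition of $\zeta$, this forces $E=0$. Thus $S=H$ and $\nu_0=h_H$. ∎

**Corollary 3.3.** *Let $H\subset G$. Then $h_X$ is rational, and it is conjugate to the characteristic of a regular nilpotent element of $\check{\mathfrak l}$. Moreover,*
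$$
\Delta(h_X)=-|h_X|^2,\qquad\Delta(\nu)\geq-|h_X|\,|\nu|\quad\text{for all }\nu.\tag{3.1}
$$

*Proof.* By Theorem 2.1, the groups $S$ and $L$ have the same roots. The sum of the positive roots of $L$ is the sum of the positive coroots of $\check L$, which is the stated characteristic. Formula (3.1) follows by minimizing $q$ along each ray. ∎

We write $\check{\mathbb O}_X$ for the nilpotent orbit with characteristic $h_X$.

## 4. S-dual varieties have symplectic singularities

A normal variety has *symplectic singularities* if its smooth locus carries a symplectic form that extends regularly to a resolution [Bea].

**Theorem 4.1.** *For every boundary condition, $M^\vee$ is a normal irreducible affine variety with symplectic singularities, of dimension $\dim G-\operatorname{rk}G+2\operatorname{rk}H$. If $\Delta(\nu)>0$ for all $\nu\neq0$, it is a cone.*

The filtration below follows [BFN1, §6]. The use of the regular locus is close to [Gi], and the final reduction to a torus is Bellamy's [Bel].

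### 4.1. The abelian algebra

Put $B=\check{\mathfrak g}^*\times_{\mathfrak t/W_G}\mathfrak t_H$. A superscript "reg" denotes the preimage of the regular elements of $\check{\mathfrak g}^*$. By Kostant's theorems, $B\to\mathfrak t_H$ is flat with normal irreducible fibres, and the irregular locus has codimension at least two in each fibre. In particular, $B$ is normal.

The hyperplanes of the weights of $N$ and $\mathfrak g$ cut $\Lambda_{\mathbb R}$ into finitely many closed rational cones $\sigma$. For each one, choose $w\in W_G$ with $w\phi(\sigma)$ dominant. Form
$$
Y_\sigma=\widetilde{\mathfrak g}\times_{\mathfrak t}\mathfrak t_H
$$
using the map $w\phi$. This is a smooth variety. The map $Y_\sigma\to B$ is projective, and is an isomorphism over $B^{\rm reg}$. For $\nu\in\sigma\cap\Lambda$, let $\mathcal L_\nu$ be the pullback of $\mathcal O(w\phi\nu)$.

**Lemma 4.2.** *The bundles $\mathcal L_\nu$ are globally generated and have no higher cohomology. There is an algebra isomorphism*
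$$
\bigoplus_{\nu\in\sigma}A^{\rm ab}_\nu\cong\bigoplus_{\nu\in\sigma}\Gamma(Y_\sigma,\mathcal L_\nu).
$$
*Moreover, $\Gamma(Y_\sigma,\mathcal L_\nu)=\Gamma(Y_\sigma^{\rm reg},\mathcal L_\nu)$.*

*Proof.* The map $\widetilde{\mathfrak g}\to\mathfrak t$ is flat, and the higher cohomology in (F3) vanishes. So cohomology commutes with base change to $\mathfrak t_H$. Together with (F1), this proves the first two assertions.

For the last, we must exclude poles along divisors outside $Y_\sigma^{\rm reg}$. Every fibre over $\mathfrak t_H$ is irreducible and meets $Y_\sigma^{\rm reg}$. Such a divisor therefore dominates $\mathfrak t_H$, and it suffices to consider the fibre over a general point $x$.

Let $\check G_x$ be the Levi subgroup centralizing $w\phi(x)$, and let $\mathcal N_x$ be its nilpotent cone. The map $(Y_\sigma)_x\to B_x$ is
$$
\check G\times^{\check G_x}\widetilde{\mathcal N}_x\longrightarrow\check G\times^{\check G_x}\mathcal N_x,
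$$
induced by the Springer resolution. The coroots of $\check G_x$ vanish on $w\phi(\mathfrak t_H)$, so $w\phi\nu$ is a character of $\check G_x$. Thus $\mathcal L_\nu$ is pulled back from $B_x$. Sections over $B_x^{\rm reg}$ extend to $B_x$ by normality. ∎

### 4.2. Finite generation and normality

For dominant $\nu\in\Lambda$, let $A_{\le\nu}\subset A$ consist of the classes supported on $\overline{\mathrm{Gr}^\nu_H}$. Let $W_\nu\subset W_H$ be the stabilizer of $\nu$.

**Lemma 4.3.** *This filtration has associated graded algebra*
$$
\operatorname{gr}A\cong\bigoplus_{\nu\text{ dominant}}(A^{\rm ab}_\nu)^{W_\nu}\subset A^{\rm ab}.
$$
*The piece of $A_{V_\lambda}$ indexed by $\nu$ vanishes unless $(\phi\nu)^+\le\lambda$. It lies in degrees at least $\Delta(\nu)$. This degree is attained if $(\phi\nu)^+=\lambda$.*

*Proof.* The equivariant cohomology of the $!$-restriction of $\mathcal A\otimes^!\phi^!\mathcal R$ to $\mathrm{Gr}^\nu_H$ is $(A_\nu^{\rm ab})^{W_\nu}$, with degrees lowered by $2\rho_{\mathfrak h}(\nu)$. By (F3), these groups have constant parity on each component of $\mathrm{Gr}_H$. The long exact sequences of the stratification therefore split into short exact sequences.

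By the localization formula, the leading term of $a\in A_{\le\nu}$ is $e_\nu a_\nu$, where
$$
e_\nu=\prod_{\alpha(\nu)>0}\alpha^{\alpha(\nu)}
$$
is the Euler class of the tangent space of $\mathrm{Gr}_H^\nu$ at $t^\nu$.

If $a\in A_{\le\nu}$ and $b\in A_{\le\nu'}$, then $ab\in A_{\le\nu+\nu'}$ and $(ab)_{\nu+\nu'}=a_\nu b_{\nu'}$. Since $e_\nu e_{\nu'}=e_{\nu+\nu'}$, leading terms multiply as claimed. The degree statements follow from (F1) and (F3). ∎

**Proposition 4.4.** *The algebra $A$ is finitely generated.*

*Proof.* The ring of multisections of finitely many globally generated line bundles on a variety projective over $B$ is finitely generated. By Lemma 4.2, the algebra $A^{\rm ab}_\tau=\bigoplus_{\nu\in\tau}A_\nu^{\rm ab}$ is therefore finitely generated for every rational polyhedral cone $\tau$.

Let $\tau$ be a closed face of the dominant chamber, with pointwise stabilizer $W_\tau$. Then $(A_\tau^{\rm ab})^{W_\tau}$ is a finitely generated subalgebra of $\operatorname{gr}A$. It contains the whole piece indexed by any $\nu$ in the relative interior of $\tau$. There are finitely many faces, so $\operatorname{gr}A$ is finitely generated. Each dominant coweight has only finitely many dominant coweights below it, so lifts of the generators generate $A$. ∎

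**Proposition 4.5.** *The variety $M^\vee$ is normal and irreducible, of the stated dimension. Its smooth locus is symplectic.*

*Proof.* By Lemma 4.2, each $A_\nu^{\rm ab}$ has vanishing local cohomology in degrees $0$ and $1$ along the irregular locus of $\check{\mathfrak g}^*$. This property passes to direct summands, extensions and filtered unions. By Lemma 4.3, it holds for $A$. Hence
$$
A=\Gamma\big((M^\vee)^{\rm reg},\mathcal O_{M^\vee}\big),
$$
and the complement of $(M^\vee)^{\rm reg}$ has codimension at least two.

By (F2), the action gives a smooth surjection $\check G\times\mathcal M_C\to(M^\vee)^{\rm reg}$. Normality, irreducibility and the dimension formula now follow from (F1).

The subvariety $\mathcal M_C=\check\mu^{-1}(\Sigma)$ is a Poisson transversal meeting every $\check G$-orbit in $(M^\vee)^{\rm reg}$. So the Poisson structure is nondegenerate at the smooth points of $(M^\vee)^{\rm reg}$. On the whole smooth locus, its degeneracy locus is a divisor, and must therefore be empty. ∎

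### 4.3. The singularities

**Proposition 4.6.** *The variety $M^{\rm ab}=\operatorname{Spec}A^{\rm ab}$ has rational singularities.*

We use a standard construction for varieties with a torus action; compare [LS].

*Proof.* By Proposition 4.5, $A^{\rm ab}$ is a domain. Each $A^{\rm ab}_\nu$ has rank one over $\mathbb C[B]$, so we may embed $A^{\rm ab}$ in the group algebra $\bigoplus_\nu\mathbb C(B)\chi^\nu$.

Choose a smooth variety $Y$, projective and birational over $B$, that dominates every $Y_\sigma$. On $Y$, the space $A_\nu^{\rm ab}$ generates a sheaf $\mathcal O_Y(D(\nu))\chi^\nu$, isomorphic to the pullback of $\mathcal L_\nu$. The divisor $D(\nu)$ is linear in $\nu$ on each cone $\sigma$, and
$$
D(\nu)+D(\nu')\le D(\nu+\nu').
$$
After blowing up, we may assume that all $D(\nu)$ are supported on one simple normal crossing divisor. Put
$$
\widetilde M=\operatorname{Spec}_Y\bigoplus_\nu\mathcal O_Y(D(\nu))\chi^\nu .
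$$
By global generation, $\widetilde M$ is closed in $M^{\rm ab}\times_BY$. Thus $\widetilde M\to M^{\rm ab}$ is proper and birational.

Take local equations $z_i$ of the boundary components, and let $D_i(\nu)$ be the coefficients of $D(\nu)$. The monomials $z^a\chi^\nu$ with $a_i+D_i(\nu)\geq0$ are indexed by the lattice points of a rational polyhedral cone. Locally, $\widetilde M$ is smooth over the corresponding normal toric variety. So it has rational singularities.

Finally, $Y\to Y_\sigma$ is a projective birational morphism of smooth varieties. Lemma 4.2 gives $H^0(\widetilde M,\mathcal O_{\widetilde M})=A^{\rm ab}$ and $H^{>0}(\widetilde M,\mathcal O_{\widetilde M})=0$. The claim follows. ∎

*Proof of Theorem 4.1.* A normal variety with rational singularities and symplectic smooth locus has symplectic singularities [Nam, Theorem 6]. This applies to $M^{\rm ab}$. The finite quotient $M^{\rm ab}/W_H$ then has symplectic singularities by [Bea, Proposition 2.4].

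By (F4), there is a birational Poisson morphism $M^\vee\to M^{\rm ab}/W_H$. Choose a resolution of $M^\vee$ that dominates a resolution of $M^{\rm ab}/W_H$. The symplectic form of $M^\vee$ agrees generically with the pullback of a regular form on the latter resolution. It therefore extends.

If $\Delta$ is positive away from zero, Lemma 4.3 shows that $A$ is nonnegatively graded with degree zero part $\mathbb C$. ∎

## 5. The proof of the main theorem

From now on $H\subset G$.

**Theorem 5.1.** *The variety $M^\vee$ has a unique closed $\check G\times\mathbb C^\times$-orbit, and $\check\mu$ maps it onto $\check{\mathbb O}_X$. For a nilpotent $e\in\mathfrak g$, the following are equivalent.*

*(a) $\mu^{-1}(\mathcal S_e)\neq\varnothing$.*

*(b) $\check\mu^{-1}(\overline{d(e)})\neq\varnothing$.*

*(c) $e$ lies in the closure of the Richardson orbit of $L$.*

*(d) $\check{\mathbb O}_X\subset\overline{d(e)}$.*

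*For regular $e$, they are equivalent to the supersymmetry inequalities.*

The proof is organized as follows:
$$
(a)\overset{\text{Step 1}}{\Longleftrightarrow}(c)\overset{\text{Step 1}}{\Longleftrightarrow}(d)\overset{\text{Steps 2–5}}{\Longleftrightarrow}(b).
$$
Step 2 constructs the closed orbit and bounds its characteristic from above. Steps 3 and 4 give the opposite bound.

### 5.1. Proof of Step 1

The set $\mu(M)$ is stable under $G\times\mathbb C^\times$. The Kazhdan action contracts $\mathcal S_e$ to $e$, and $G\cdot\mathcal S_e$ is an open neighbourhood of $e$. Hence (a) holds if and only if $e\in\overline{\mu(M)}$. By Theorem 2.1, this is (c).

By Corollary 3.3, the Richardson orbit of $L$ is $d(\check{\mathbb O}_X)$. So (2.1) gives the equivalence of (c) and (d).

If $e$ is regular, then $d(e)=0$ and (d) says that $h_X=0$. By (3.1), this is equivalent to $\Delta\geq0$.

### 5.2. Proof of Step 2

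The argument with the closed orbit is modelled on [BZSV, §3].

Since $\mathrm{Gr}_H\to\mathrm{Gr}_G$ is injective, we have $A^{\check G}=\mathbb C[\mathfrak t_H]^{W_H}$. Thus $\mathbb C^\times$ contracts $M^\vee/\!/\check G$ to a point. Let $M_0$ be the unique closed $\check G$-orbit over that point. It is $\mathbb C^\times$-stable, and it lies in every non-empty closed $\check G\times\mathbb C^\times$-stable subset.

Fix $y\in M_0$. The orbit of $\check e=\check\mu(y)$ is conical, so $\check e$ is nilpotent. Let $\check h$ be its characteristic.

**Lemma 5.2.** *We have $|\check h|\le|h_X|$.*

*Proof.* The stabilizer of $y$ in $\check G\times\mathbb C^\times$ is reductive and surjects onto $\mathbb C^\times$. Let $K$ be its intersection with $\check G$. Its Lie algebra is $\mathfrak k\oplus\mathbb C(-\eta,1)$ for a unique $\eta$ orthogonal to $\mathfrak k$. The element $\eta$ is rational semisimple and is centralized by $K$.

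As $\check\mu$ has weight $2$, we have $[\eta,\check e]=2\check e$. Choose the $\mathfrak{sl}_2$-triple of $\check e$ so that $\eta-\check h$ centralizes it. Then $\eta-\check h$ is orthogonal to $\check h$, so $|\check h|\le|\eta|$.

Assume $\eta\neq0$. For sufficiently divisible $n>0$, take the irreducible representation $V_\lambda$ with extremal weight $-n\eta$. The group $K$ fixes the corresponding extremal vector, because $\eta\perp\mathfrak k$ and $K$ has finitely many components. This vector defines a nonzero equivariant map $M_0\to V_\lambda$ of degree $-|\eta||\lambda|$. Since $M_0$ is closed and $\check G$ is reductive, it extends to an element of $A_{V_\lambda}$ of that degree.

By Lemma 4.3 and (3.1), all degrees in $A_{V_\lambda}$ are at least $-|h_X||\lambda|$. Hence $|\eta|\le|h_X|$. ∎

If $h_X=0$, this already gives $\check e=0$. In Steps 3 and 4 we assume $h_X\neq0$.

### 5.3. Proof of Step 3

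Let $\nu_0\in\Lambda$ be a positive multiple of $h_X$, and set
$$
\lambda=\nu_0^+,\qquad V=V_\lambda,\qquad k=|h_X||\lambda|=-\Delta(\nu_0).
$$
By Lemma 4.3, there is a nonzero $f\in A_V$ of degree $-k$. We realize $f$ as a morphism of sheaves on a finite-dimensional space, using a variant of the global models of [GN].

Regard $g\in\mathrm{Gr}_G$ as a $G$-bundle on $\mathbb P^1$ trivialized away from $0$. Let $\widetilde Z$ parametrize triples $(g,\mathcal P,s)$, where:

- $g\in\overline{\mathrm{Gr}_G^\lambda}$;
- $\mathcal P$ is a reduction of this bundle to $H$, equal to the standard reduction at $\infty$;
- $s\in H^0(\mathbb P^1,\mathcal P_N(m\cdot\infty))$, where $\mathcal P_N$ is the associated vector bundle.

A reduction $\mathcal P$ is a map $\mathbb P^1\setminus\{0\}\to G/H$ whose pole at $0$ is bounded in terms of $\lambda$. So the pairs $(g,\mathcal P)$ form a scheme of finite type. We take $m$ large enough that the spaces of sections below have the dimension given by Riemann–Roch.

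Embed $X$ as a closed subvariety of a representation of $G$. Then $(\mathcal P,s)$ gives a Laurent polynomial map $\mathbb C^\times\to X$ with bounded poles. These maps lie in a finite-dimensional vector space $Z$. The scheme $\widetilde Z$ is closed in $Z\times\overline{\mathrm{Gr}_G^\lambda}$, so the projection
$$
\pi:\widetilde Z\to Z
$$
is projective. The determinant line bundle of our faithful representation gives a relatively ample class $\ell$. Everything is $H$-equivariant.

The stack of $H$-bundles on $\mathbb P^1$ framed at $\infty$ is smooth of dimension zero. A pair $(g,\mathcal P)$ is the same as such a bundle together with a modification at $0$ of the induced $G$-bundle, of the prescribed type, whose result is trivial. Triviality is an open condition. Thus $\widetilde Z$ is open in a bundle of Schubert varieties over a smooth stack.

In particular, the preimage in $\widetilde Z$ of each $G(\mathcal O)$-orbit is smooth. Also, the $!$-pullback of $\mathrm{IC}_V$ is the intersection complex $\mathcal F$ of $\widetilde Z$, up to a shift on each component.

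Let $Z_0=N[t]_{\le m}\subset Z$ be the space of maps with standard $\mathcal P$ and $s$ regular at $0$. Put $n_0=\dim Z_0$ and $\delta=\mathbb C_{Z_0}[n_0]$. Then
$$
\pi^{-1}(Z_0)=\{(g,s):g\in\mathrm{Gr}_H\cap\overline{\mathrm{Gr}_G^\lambda},\ s\in N[t]_{\le m}\cap gN(\mathcal O)\}
$$
is a finite-dimensional approximation of $R_{H,N}$. Base change gives
$$
A_V=\operatorname{Ext}^*_H(\delta,\pi_*\mathcal F).\tag{5.1}
$$

To check the grading, consider the part of $\pi^{-1}(Z_0)$ over $\mathrm{Gr}_H^\nu$. Its dimension $d_\nu$ and the dimension $D_\nu$ of the stratum of $\widetilde Z$ containing it are
$$
d_\nu=\rho_{\mathfrak h}(\nu)+n_0-\sum_\xi\max(\xi(\nu),0),\qquad D_\nu=\rho_{\mathfrak g}(\nu)+n_0-\sum_\xi\xi(\nu).
$$
We get $D_\nu-2d_\nu+n_0=\Delta(\nu)$, in agreement with Lemma 4.3.

**Lemma 5.3.** *The perverse cohomology of $\pi_*\mathcal F$ lies in degrees between $-k$ and $k$.*

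*Proof.* Let $U$ be a connected component of the preimage of $\mathrm{Gr}_G^{\lambda'}$, where $\lambda'\le\lambda$, and put $D=\dim U$. We bound the dimension of $U\times_ZU$.

Two points with the same image have $H$-bundles $\mathcal P_1,\mathcal P_2$ identified away from $0$. Fix their relative position $\nu$. Then $\nu^+\le\lambda+\lambda^*$, so $|\nu|\le2|\lambda|$. The data to be chosen are the following.

- The framed pair $(\mathcal P_1,\mathcal P_2)$ contributes dimension $\rho_{\mathfrak h}(\nu)$.
- The common trivial modification lies in a fibre of a convolution morphism. By semismallness [MV], it contributes at most $\dim\mathrm{Gr}_G^{\lambda'}-\frac12\rho_{\mathfrak g}(\nu)$.
- The section is regular for both bundles. Their associated vector bundles have equal degree, so this imposes $\rho_N(\nu)$ conditions on a section for $\mathcal P_1$.

By (3.1), the total is at most
$$
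D+\rho_{\mathfrak h}(\nu)-\tfrac12\rho_{\mathfrak g}(\nu)-\rho_N(\nu)=D-\tfrac12\Delta(\nu)\le D+k .
$$
Hence the locus where $\pi|_U$ has fibres of dimension $j$ has dimension at most $D+k-2j$. It follows that $(\pi|_U)_!$ sends a local system shifted by $D$ into perverse degrees at most $k$.

Applying this to all strata bounds $\pi_*\mathcal F$ from above. Verdier duality gives the lower bound. ∎

For $a,b\in A_V$, viewed as morphisms by (5.1), define the intersection form
$$
I(a,b)=\mathbb Db\circ a\in\operatorname{Ext}_H^*(\delta,\delta)=\mathbb C[\mathfrak t_H]^{W_H}.
$$

**Proposition 5.4.** *There is $b\in A_V$ of degree $-k$ with $I(\ell^kf,b)=1$.*

*Proof.* By Lemma 5.3, $f$ is a nonzero morphism from the simple perverse sheaf $\delta$ to ${}^p\mathcal H^{-k}(\pi_*\mathcal F)$. The target is semisimple by the decomposition theorem. By relative hard Lefschetz, $\ell^k$ maps it isomorphically onto ${}^p\mathcal H^k(\pi_*\mathcal F)$ [BBD].

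Thus $\ell^kf$ exhibits $\delta$ as a summand of the top perverse cohomology. Let $b$ be the Verdier dual of a projection onto this summand. ∎

### 5.4. Proof of Step 4

We translate Proposition 5.4 into an identity of functions on $M^\vee$. Multiplication in $A$ and evaluation give a pairing
$$
\langle\ ,\ \rangle:A_V\times A_{V^*}\to A^{\check G}.
$$

**Lemma 5.5.** *There is a degree-preserving isomorphism $A_V\to A_{V^*}$, $b\mapsto b^\dagger$, such that $I(a,b)=\langle a,b^\dagger\rangle$. Moreover, $\ell$ acts on a covariant $a:M^\vee\to V$ by $a\mapsto\pm\check\mu\cdot a$.*

*Proof.* The stack $H(\mathcal O)\backslash R_{H,N}$ classifies two $H$-bundles on the disc, identified away from the origin, with a section regular for both. Exchanging the bundles carries $\mathrm{IC}_V$ to $\mathrm{IC}_{V^*}$. This gives an isomorphism $b\mapsto b^\dagger$, linear over $\mathbb C[\mathfrak t_H]^{W_H}$. It preserves degrees because $\Delta(-\nu)=\Delta(\nu)$.

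We compare the pairings over $\mathbb C(\mathfrak t_H)$, using the components of (F4). Write
$$
a_\nu=c\,r^\nu,\qquad b_\nu=c'r^\nu,
$$
where $c,c'$ lie in the localized costalk of $\mathrm{IC}_V$ at $t^\nu$. Let $[c,c']$ be their local intersection number, defined by the map from costalk to stalk and by self-duality.

*The algebraic pairing.* The exchange sends $c'r^\nu$ to $\pm c'^\dagger r^{-\nu}$. Here $c'^\dagger$ is the corresponding costalk class of $\mathrm{IC}_{V^*}$, and the sign is $e_\nu/e_{-\nu}$. Only components with opposite indices contribute to $\langle a,b^\dagger\rangle$.

The evaluation $\mathrm{IC}_V*\mathrm{IC}_{V^*}\to\mathrm{IC}_0$ is the Verdier pairing, so it sends the product of $c$ and $c'^\dagger$ to $\pm[c,c']$. By (F1), the contribution of $\nu$ is
$$
\pm[c,c']\prod_\xi\xi^{|\xi(\nu)|}.\tag{5.2}
$$

*The intersection form.* The class $a_\nu$ is pushed forward from
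$$
R_\nu=N[t]_{\le m}\cap t^\nu N(\mathcal O)\subset\widetilde Z .
$$
These subsets are disjoint, so components with distinct indices are orthogonal. For equal indices, the self-intersection formula gives $[c,c']$ times three Euler classes.

The first comes from deformations of the reduction $\mathcal P$. It is the virtual Euler class of $R\Gamma(\mathbb P^1,\mathcal P_{\mathfrak g/\mathfrak h}(-\infty))$. A pair of weights $\pm\alpha$ occurs with opposite multiplicities $\mp\alpha(\nu)$, so this class is $\pm1$.

The other two are the Euler classes of the normal spaces of $R_\nu$ in $H^0(\mathcal P_N(m\cdot\infty))$ and in $Z_0$. Their product is
$$
\prod_\xi\xi^{\max(-\xi(\nu),0)}\cdot\prod_\xi\xi^{\max(\xi(\nu),0)}.
$$
We obtain (5.2) again.

The signs above depend only on the parities of $\rho_{\mathfrak g}(\nu)$ and $\rho_{\mathfrak h}(\nu)$. They are therefore constant on the components of $\mathrm{Gr}_H$, and we absorb them into $\dagger$. This proves the first assertion.

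For the second, $\ell$ multiplies the $\nu$-component by the linear function $x\mapsto\pm(\nu,x)$. By (F3), a covariant in $C_\nu$ is an equivariant $V$-valued section of $\mathcal O(\nu)$. At a regular semisimple point over $x\in\mathfrak t$, its value lies in the corresponding weight space of $V$. So $\check\mu$ also multiplies it by $\pm(\nu,x)$. This identity extends to all of $\widetilde{\mathfrak g}$ by density, and survives base change to $\mathfrak t_H$. ∎

### 5.5. Proof of Step 5

If $h_X\neq0$, Proposition 5.4 and Lemma 5.5 give
$$
\langle\check\mu^k\cdot f,\,b^\dagger\rangle=\pm1\qquad\text{on all of }M^\vee .
$$
Evaluating at $y\in M_0$ shows that $\check e^{\,k}$ acts nontrivially on $V_\lambda$. By the representation theory of $\mathfrak{sl}_2$, the largest eigenvalue of $\check h$ on $V_\lambda$ is then at least $k$. Using Lemma 5.2, we obtain
$$
|h_X||\lambda|=k\le(\check h^+,\lambda)\le|\check h||\lambda|\le|h_X||\lambda| .
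$$
Equality holds throughout. As $\lambda$ is a positive multiple of $h_X^+$, this gives $\check h^+=h_X^+$. For $h_X=0$, the same equality follows from Lemma 5.2 alone.

A nilpotent orbit is determined by its characteristic, so $\check\mu(M_0)=\check{\mathbb O}_X$.

Finally, $\check\mu^{-1}(\overline{d(e)})$ is closed and stable under $\check G\times\mathbb C^\times$. It is non-empty if and only if it contains $M_0$. This proves that (b) and (d) are equivalent, and completes the proof of Theorem 5.1. ∎

## 6. An algorithm for supersymmetry

Theorem 5.1 decides supersymmetry from the weights of $\mathfrak g$, $\mathfrak h$ and $N$.

1. Cut $\Lambda_{\mathbb R}$ into cones along the hyperplanes of these weights. On each cone, $\Delta$ is linear.
2. Minimize $\Delta+\frac12|\cdot|^2$ on each cone. This requires one orthogonal projection for each face. Keep a point $h_X$ with the smallest value.
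3. Move $h_X$ to the dominant chamber of $G$. The result is the weighted Dynkin diagram of $\check{\mathbb O}_X$.
4. The system with Nahm pole $e$ is supersymmetric exactly when $\check{\mathbb O}_X\subset\overline{d(e)}$.

For regular $e$, it suffices to check $\Delta\geq0$ on generators of the cones. If these finitely many inequalities hold, every Nahm pole is allowed.

## 7. Examples

**Example 7.1** (one NS5-brane). Let $G=H=GL_n$ and $N=\operatorname{Hom}(\mathbb C^m,\mathbb C^n)$, with $m<n$. Then
$$
\Delta(\nu)=m\sum_i|\nu_i|-\sum_{i<j}|\nu_i-\nu_j| .
$$
The generic stabilizer is $GL_{n-m}$, so $\check{\mathbb O}_X$ has Jordan type $(n-m,1^m)$. If $e$ has Jordan type $\kappa$, condition (d) reads
$$
\kappa_1+\dots+\kappa_j\le m+j\qquad\text{for all }j .
$$
These are the inequalities $j+v_1+v_{-j}-v_0\geq0$ of [Ga], with $v_1=m$, $v_0=n$ and $v_{-j}=n-\kappa_1-\dots-\kappa_j$. For $m=0$ and $\kappa=(n)$, they give the original s-rule $n\le1$.

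**Example 7.2** (an orientifold boundary). For $X=GL_{2n}/Sp_{2n}$, the generic stabilizer of $M$ is $SL_2^n$. Thus $\check{\mathbb O}_X$ has Jordan type $(2^n)$. A Nahm pole preserves supersymmetry exactly when none of its Jordan blocks has size greater than $n$.

**Example 7.3** (an exceptional group). Let $G=H$ be simply connected of type $E_6$, and let $N$ be its $27$-dimensional representation. This is not a spherical variety. The generic stabilizer on $N\oplus N^*$ is $\mathrm{Spin}_8$. Thus $\check{\mathbb O}_X$ is the orbit $D_4$, and the allowed Nahm poles form the closure of the orbit $2A_2$.

**Example 7.4** (Moore–Tachikawa varieties). Let $H$ be any connected reductive group, embedded diagonally in $G=H^b$, and let $N=0$. Then $M^\vee$ is the genus zero Moore–Tachikawa variety of $\check H$ with $b$ punctures, as defined in [BFN2, §5].

By Theorem 4.1, it is a normal affine variety with symplectic singularities, of dimension $b\dim H-(b-2)\operatorname{rk}H$. Here $\Delta=(b-2)\rho_{\mathfrak h}$, so it is a cone when $H$ is semisimple and $b\geq3$.

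A variety with symplectic singularities has finitely many symplectic leaves [Ka]. Arakawa [Ar] identifies these varieties with the associated varieties of the genus zero chiral algebras of class $\mathcal S$. Those chiral algebras are therefore quasi-lisse in every type.
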